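\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\sS}{\mathscr S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\sN}{\mathsf N}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Op}{\mathrm{Op}}

\title{Gaussian moments of theta lifts on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k\geqslant 4$ be even and $n\geqslant 2k+3$ be odd. We exhibit closed arithmetic hyperbolic $n$-manifolds with an infinite orthonormal sequence of Hecke--Maass forms which is bounded in $L^k$, and whose moments of order at most $k$ converge to those of Berry's random wave. This confirms the random wave prediction to arbitrarily high order, where earlier results stop at the fourth moment. The forms are theta lifts from a Shimura curve, and the proof combines the Siegel--Weil formula with an estimate for a Gowers norm. We deduce that there are closed hyperbolic manifolds on which Courant's bound for the number of nodal domains is attained up to a constant.
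\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Berry's random wave model \cite{Berry} predicts that an eigenfunction of large frequency on a closed negatively curved manifold looks, near a random point, like a Gaussian superposition of plane waves. In its strong form it says that the $L^p$ norms stay bounded and the moments become Gaussian. For arithmetic surfaces this has been conjectured since the experiments of Hejhal and Rackner \cite{HR}, and it has been confirmed in important cases up to the fourth moment. Higher moments have remained out of reach.

In higher dimensions the prediction has exceptions, and the standard ones are theta lifts. Extending work of Rudnick and Sarnak \cite{RS}, Brumley and Marshall \cite{BM} showed that on congruence hyperbolic $n$-manifolds defined by anisotropic quadratic forms, with $n\geqslant3$ odd, lifts from $\SL_2$ of frequency $\lambda$ can take values as large as $\lambda^{(n-2)/2-\epsilon}$. For $n\geqslant 5$ even the fourth moment of such forms is unbounded.

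In this paper we show that a change of rational structure reverses this behavior. We keep the real groups $\mathrm O(n,1)$ and $\SL_2(\R)$, but replace the dual pair by an inner form, defined by a skew-Hermitian form over a quaternion division algebra $B$. The lifts then come from a compact Shimura curve. Theorem \ref{main} says that they have Gaussian moments up to order about $n/2$, and that the same holds for their joint moments at the scale of the wavelength. Thus any prescribed number of moments can be reached on a suitable closed hyperbolic manifold. Theorem \ref{nodal} is an application to nodal domains.

We write a lift as an average of theta functions whose Schwartz data are bounded, except in one real variable which carries all the oscillation. The proof then has three steps.
\begin{enumerate}[label=(\alph*)]
\item\label{stepa} The Siegel--Weil formula expresses a moment of even order $l$ as a sum over maximal isotropic subspaces of $B^l$. Because $B$ is a division algebra, each of them is a graph, and contributes a matrix coefficient of a unitary operator. This bounds the moments.
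\item\label{stepb} The subspaces which split along pairs of coordinates give the Gaussian main term. All others are controlled by the Gowers $U^3$ norm in the oscillating variable.
\item\label{stepc} This norm tends to zero. Roughly speaking, the horocycle flow preserves it, yet acts through phases with non-zero third derivative, which destroy quadratic structure.
\end{enumerate}

\section{Main results}

\subsection{Statement of main theorems}

Let $B$ be an indefinite quaternion division algebra over $\Q$. Let $V$ be a right $B$-vector space of rank $r$ with a non-degenerate skew-Hermitian form, and let $\bG=\mathrm U(V)$ be its isometry group. At a place $v$ where $B$ splits, $\bG(\Q_v)$ is the orthogonal group of a quadratic space of dimension $2r$. We assume that
\[
\bG(\R)\simeq \mathrm O(n,1),\qquad n=2r-1.
\]
For instance, let $B$ have generators with $\mathbf i^2=-1$, $\mathbf j^2=3$, $\mathbf{ij}=-\mathbf{ji}$, and take the diagonal form $\langle \mathbf i,\dots,\mathbf i,\mathbf j\rangle$. An isotropic vector in $V$ would give a totally isotropic plane in $\R^{n,1}$. So $V$ is anisotropic, and the congruence subgroups $\Gamma$ of $\bG(\Q)$ lying in $G=\mathrm{SO}(n,1)^0$ are cocompact.

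For torsion-free $\Gamma$, the quotient $Y=\Gamma\backslash\mathbb H^n$ is a closed manifold with oriented frame bundle $\Gamma\backslash G$. We give both their probability measures. A \emph{Hecke--Maass form of frequency $\lambda$} is a Laplace eigenfunction on $Y$, with eigenvalue $\lambda^2+(n-1)^2/4$, which is also an eigenfunction of the Hecke correspondences of $Y$ away from a fixed finite set of primes.

Write $\mathfrak g=\mathfrak{so}(n)\oplus\mathfrak p$ and identify $\mathfrak p$ with the tangent space $\R^n$. For random $g\in\Gamma\backslash G$, the function $y\mapsto f(g\exp(y/\lambda))$ is a random field on $\R^n$. Berry's conjecture, in the form given in \cite{ABL}, compares it with the centered Gaussian field of covariance $\cJ(y-y')$, where $\cJ(y)$ is the mean of $e^{i\langle y,w\rangle}$ over $w\in S^{n-1}$. The moments of this Gaussian field are given by Wick's sum over the partitions $\mathcal P$ of $\{1,\dots,l\}$ into pairs.

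\begin{theorem}\label{main}
Let $k\geqslant4$ be even, and let $V$ be as above with $n\geqslant 2k+3$. There is a torsion-free congruence subgroup $\Gamma$ such that $Y=\Gamma\backslash\mathbb H^n$ carries an orthonormal sequence $(f_j)_{j\geqslant1}$ of real Hecke--Maass forms, of frequencies $\lambda_j\asymp j^{1/2}$, with the following properties.
\begin{enumerate}
\item\label{m1} We have $\|f_j\|_k\ll1$. More generally, $\|\sum_j a_jf_j\|_k\ll(\sum_j|a_j|^2)^{1/2}$ for all $(a_j)\in\ell^2$.
\item\label{m2} For all $l\leqslant k$ and $y_1,\dots,y_l\in\R^n$,
\[
\lim_{j\to\infty}\int_{\Gamma\backslash G}\prod_{a=1}^l f_j\big(g\exp(y_a/\lambda_j)\big)\,dg=\sum_{\mathcal P}\prod_{\{a,b\}\in\mathcal P}\cJ(y_a-y_b).
\]
In particular, $\int_Y f_j^l$ tends to $1\cdot3\cdots(l-1)$ for even $l$, and to $0$ for odd $l$.
\item\label{m3} We have $\|f_j\|_\infty\ll\lambda_j$.
\end{enumerate}
\end{theorem}

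Let $\mathcal N(f)$ be the number of nodal domains of a real eigenfunction $f$ of frequency $\lambda$. Courant's theorem and Weyl's law give $\mathcal N(f)\ll\lambda^n$.

\begin{theorem}\label{nodal}
Let $V$ be as above with $n\geqslant 11$. There is a torsion-free congruence subgroup $\Gamma$ such that $\Gamma\backslash\mathbb H^n$ carries a sequence of real Hecke--Maass forms $f$, of frequencies $\lambda\to\infty$, with $\mathcal N(f)\asymp\lambda^n$.
\end{theorem}

\begin{remark}
The range of $k$ in \eqref{m1} is optimal up to a factor of about $2$. The $f_j$ with $\lambda_j\leqslant T$ span a space of dimension $\asymp T^2$, which therefore contains some $f$ with $\|f\|_\infty\gg T\|f\|_2$. Since $\|f\|_\infty\ll T^{n/p}\|f\|_p$ on this space, the inequality for linear combinations fails in $L^p$ for $p>n$.
\end{remark}

\begin{remark}
We do not prove Berry's conjecture itself. The $f_j$ have density zero in the spectrum, on a given manifold we obtain only finitely many moments, and we give no rate of convergence. The forms in Theorem \ref{nodal} are well-chosen combinations of boundedly many lifts of a single form.
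\end{remark}

\subsection{Relation to literature}

On arithmetic surfaces, essentially optimal $L^4$ bounds are due to Luo \cite{Luo} for dihedral forms and to Ki \cite{Ki} for the modular surface. The Gaussian fourth moment was obtained by Buttcane and Khan \cite{BK} under the Lindel\"of hypothesis, by Humphries and Khan \cite{HK} for dihedral forms, and for the modular surface in a recent preprint of Zhu \cite{Zhu}. We know of no earlier orthonormal sequence of eigenfunctions on a closed negatively curved manifold that has been shown to be bounded in $L^6$. For comparison, Sogge's general bound \cite{Sogge} in the setting of Theorem \ref{main} is $\|f\|_k\ll\lambda^{(n-1)/2-n/k}$. Lower bounds for nodal counts on arithmetic surfaces, well short of Courant's order, are proved in \cite{GRS,JJ}.

Several of our tools come from elsewhere. Our dual pair, and the inner product formula for it, were used by Li \cite{Li} to construct cohomology classes. The Siegel--Weil formula was applied to triple products by Harris and Kudla \cite{HaK}. Steps \ref{stepa} and \ref{stepb} have finite analogues in quantum information theory. There, moments of stabilizer states are sums over Lagrangian subspaces \cite{GNW}, and such states are detected by the purity of a convolution \cite{BGJ} or by the $U^3$ norm \cite{AD}. Lemma \ref{purity} is modeled on these ideas. In Step \ref{stepc}, the use of unipotent invariance to identify a microlocal limit is as in \cite{NV}, and the iterated subdivision is that of Pramanik and Seeger \cite{PS}. Theorem \ref{nodal} uses the barrier method of Nazarov and Sodin \cite{NS}.

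\subsection{Relation to the concentration of theta lifts}

The exponent in Theorem \ref{main}\eqref{m3} does not depend on $n$, whereas the lifts in \cite{BM} have sup norm exponent at least $(n-2)/2$. Both families come from the same local correspondence at the non-compact real place. The difference appears in Step \ref{stepa}. For the split group $\SL_2$ the Siegel--Weil formula also involves subspaces which are not graphs. These contribute terms such as $\int|\psi|^4$, where $\psi$ is the oscillating function, and such terms are not controlled by $\|\psi\|_2$.

\subsection{Outline of the paper}

Section \ref{sec:notation} recalls the Weil representation, and Section \ref{sec:gowers} contains three inequalities for the $U^3$ norm. Steps \ref{stepa} and \ref{stepb} are carried out in Section \ref{sec:moments}. We construct the lifts in Section \ref{sec:lifts} and carry out Step \ref{stepc} in Section \ref{sec:uniform}. The theorems are deduced in Section \ref{sec:proofs}.

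\section{Notation and review of the theta correspondence}\label{sec:notation}

From now on $k\geqslant4$ is even and $n\geqslant2k+3$. Thus $r\geqslant k+2$ and $n\geqslant11$.

\subsection{Groups}

For a compact open subgroup $K_f\subset\bG(\A_f)$ we put $\Gamma=\bG(\Q)\cap GK_f$. We write $[\mathbf H]=\mathbf H(\Q)\backslash\mathbf H(\A)$. All compact quotients carry probability measures, so integrals over $\Gamma\backslash G$ do not change when $K_f$ is shrunk.

Let $\bG'_m=\{\gamma\in \mathrm{GL}_m(B):\gamma\,{}^t\bar\gamma=1\}$, acting on the right on row vectors in $V^m$. It is an inner form of $\mathrm{Sp}_{2m}$. The group $\bG'=\bG'_1$ consists of the elements of reduced norm one, and $\bG'(\R)=\SL_2(\R)$. As $B$ is indefinite, we may fix $\iota\in B$ of reduced norm $-1$.

\subsection{The Weil representation}

The reduced trace of the skew-Hermitian form makes $V$ a symplectic space over $\Q$, on which right multiplication by $b\in B$ scales the form by the reduced norm of $b$. Let $\rho(x)$, for $x\in V(\A)$, be the operators of the Heisenberg representation. Let $\sS=\sS_\infty\otimes\sS_f$ be its space of smooth vectors, and $\theta:\sS\to\C$ the theta distribution. We use the same letters for $V^m$. Parseval's formula reads
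\begin{equation}\label{parseval}
\int_{[V^m]}\theta(\rho(x)\alpha)\overline{\theta(\rho(x)\alpha')}\,dx=\langle\alpha,\alpha'\rangle.
\end{equation}

The Weil representation $\omega$ restricts to a representation of $\bG(\A)\times\bG'(\A)$, and $\theta$ is invariant under the rational points \cite{Kudla,Li}. Hence
\[
\theta_\alpha(g)=\theta(\omega(g)\alpha)\qquad(g\in G)
\]
is a function on $\Gamma\backslash G$ once $K_f$ fixes $\alpha$. Each $\gamma\in\bG'_m(\Q)$ acts by a unitary operator $\omega(\gamma)$ which preserves $\theta$ and satisfies $\omega(\gamma)\rho(x\gamma)=\rho(x)\omega(\gamma)$. Since $\iota$ reverses the symplectic form, there is also an antiunitary operator $C$ with
\begin{equation}\label{C}
C\rho(x\iota)=\rho(x)C,\qquad \theta(C\alpha)=\overline{\theta(\alpha)}.
\end{equation}
It is complex conjugation in a rational Schr\"odinger model, composed with the action of a rational symplectic matrix. It commutes with $G$, because $G$ has no non-trivial characters.

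\subsection{The oscillating variable}

We have $V(\R)=\R^{n,1}\otimes\R^2$, with $B\otimes\R=M_2(\R)$ acting on the second factor. We realize $\sS_\infty$ as $\sS(\R\times\R^n)$, where the first variable runs along a negative line and $G$ acts linearly. Put $\sS^+=\sS(\R^n)\otimes\sS_f$. A set of vectors $\beta=\beta_\infty\otimes\beta_f\in\sS^+$ is called \emph{bounded} if the $\beta_\infty$ form a bounded subset of $\sS(\R^n)$ and the $\beta_f$ form a finite set.

Matrices over $B$ respect the splitting $\R^{n,1}=\R\oplus\R^n$. We may therefore factor
\[
\omega(\gamma)=\sigma(\gamma)\otimes\omega^+(\gamma),\qquad C=C^-\otimes C^+,
\]
where $\sigma(\gamma)$ is unitary and $C^-$ is antiunitary on $L^2(\R^m)$. For $m=1$ the same holds for all elements of $\SL_2(\R)$. In that case $\sigma$ is the oscillator representation of the double cover $\mathrm{Mp}_2(\R)$, and $\omega^+$ acts on $\sS(\R^n)$ as $\bar\sigma^{\otimes n}$.

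\section{The Gowers norm}\label{sec:gowers}

For $\psi\in L^2(\R)$, the $U^3$ norm is defined by
\[
\|\psi\|_U^8=\int_{\R\times\R^3}\prod_{e\in\{0,1\}^3}\mathcal C^{|e|}\psi(\xi+e\cdot h)\,d\xi\,dh,
\]
where $\mathcal C$ is complex conjugation. We recall its basic properties; see \cite{ET}. The Gowers--Cauchy--Schwarz inequality bounds the same integral, formed with eight functions $\psi_e$, by $\prod\|\psi_e\|_U$. Next, the four vertices with $|e|\leqslant1$ are unimodular coordinates for $(\xi,h)$, and so are the other four. The ordinary Cauchy--Schwarz inequality thus gives
\begin{equation}\label{young}
\int\prod_e|\psi_e(\xi+e\cdot h)|\,d\xi\,dh\leqslant\prod_e\|\psi_e\|_2,
\end{equation}
and likewise with $\Z$ in place of $\R$. In particular $\|\psi\|_U\leqslant\|\psi\|_2$.

For $x\in\R^2$ put $\widetilde\psi(x)=\langle\rho(x)\psi,\psi\rangle$. We normalize $dx$ so that $\|R\|_{\rm HS}^2=\int|\mathrm{tr}(R\rho(x))|^2dx$ for trace class operators $R$ on $L^2(\R)$. Plancherel's theorem gives
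\begin{equation}\label{ambig}
\|\psi\|_U^8=\int_{\R^2}|\widetilde\psi(x)|^4\,dx.
\end{equation}
It follows that $\|\cdot\|_U$ is invariant under $C^-$ and under $\sigma(\mathrm{Mp}_2(\R))$, in particular under unitary dilations.

\begin{lemma}\label{purity}
If $\gamma\in\bG'_m(\Q)$ is not a monomial matrix, then for all unit vectors $\psi_a,\psi'_a\in L^2(\R)$,
\[
\big|\langle\psi_1'\otimes\dots\otimes\psi_m',\sigma(\gamma)(\psi_1\otimes\dots\otimes\psi_m)\rangle\big|\ll_\gamma\max_a\|\psi_a\|_U.
\]
\end{lemma}

\begin{proof}
Some row of $\gamma$, say the $i$-th, has two non-zero entries $\gamma_{ib},\gamma_{ic}$. They are invertible in $B$, hence in $M_2(\R)$. Let $\Psi=\sigma(\gamma)(\bigotimes\psi_a)$, and let $R$ be the partial trace of the projection onto $\C\Psi$ over all variables except the $i$-th. The square of the left-hand side is at most $\langle R\psi_i',\psi_i'\rangle\leqslant\|R\|_{\rm HS}$. Moreover $\mathrm{tr}(R\rho(x))=\prod_a\widetilde\psi_a(x\gamma_{ia})$ and $|\widetilde\psi_a|\leqslant1$. By Cauchy--Schwarz and \eqref{ambig},
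\[
\|R\|_{\rm HS}^2\leqslant\int|\widetilde\psi_b(x\gamma_{ib})|^2|\widetilde\psi_c(x\gamma_{ic})|^2dx\ll_\gamma\|\psi_b\|_U^4\|\psi_c\|_U^4\leqslant\|\psi_b\|_U^4.\qedhere
\]
\end{proof}

\begin{lemma}\label{decouple}
Let $\delta>0$, and let $\psi_j\in L^2(\R)$ be finitely many functions, with $\psi_j$ supported in $[(j-1)\delta,(j+2)\delta]$. Then $\|\sum\psi_j\|_U^2\ll\sum\|\psi_j\|_U^2$, with an absolute constant.
\end{lemma}

\begin{proof}
Expand $\|\sum\psi_j\|_U^8$ as a sum over tuples $(j_e)$. A term vanishes unless $j_e=j+e\cdot h+O(1)$ for some $(j,h)\in\Z\times\Z^3$, and it is at most $\prod_e\|\psi_{j_e}\|_U$ in absolute value. For each of the boundedly many choices of the $O(1)$ terms, \eqref{young} on $\Z$ bounds the sum over $(j,h)$ by $(\sum\|\psi_j\|_U^2)^4$.
\end{proof}

\begin{lemma}\label{oscillate}
Let $\psi\in L^2(\R)$ be supported in a fixed compact interval in $(0,\infty)$, and let $\psi_j$ be its restriction to $[j\delta,(j+1)\delta]$. For all $S,\delta>0$,
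\[
\frac1S\int_0^S\|e^{-is/\xi^2}\psi\|_U^8\,ds\ll\frac{\|\psi\|_2^8}{S\delta^3}+\|\psi\|_2^6\max_j\|\psi_j\|_2^2.
\]
\end{lemma}

\begin{proof}
The twist multiplies the integrand defining $\|\psi\|_U^8$ by $e^{-is\Delta}$, where $\Delta=\sum_e(-1)^{|e|}(\xi+e\cdot h)^{-2}$. The third derivative of $\xi^{-2}$ does not vanish, so $|\Delta|\gg|h_1h_2h_3|$ on the support. Where all $|h_i|>\delta$, the average over $s$ is $O(1/S\delta^3)$, and \eqref{young} gives the first term.

By symmetry it remains to treat $|h_1|\leqslant\delta$, where we take absolute values and expand $|\psi|=\sum|\psi_j|$. Only tuples $j_e=j+e_2j'+e_3j''+O(1)$ occur, and each contributes at most $\prod_e\|\psi_{j_e}\|_2$. Bound the two factors with $e_2=e_3=1$ by their maximum. The other six form three pairs, which depend on the independent variables $j$, $j+j'$ and $j+j''$. Each pair sums to $O(\|\psi\|_2^2)$.
\end{proof}

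\section{Moments of theta functions}\label{sec:moments}

\subsection{The Siegel--Weil formula}

Give the left $B$-space $B^l$ the Hermitian form $\sum x_a\bar x'_a$. The vector $(1,\iota)$ is isotropic, so $B^{2m}$ is hyperbolic. For $l=2m$, a \emph{Lagrangian} is a totally isotropic subspace $\Lambda\subset B^l$ of rank $m$. Then $V\otimes_B\Lambda$ is a Lagrangian subspace of the symplectic space $V^l$, and we set
\[
\delta_\Lambda(\alpha)=\int_{[V\otimes_B\Lambda]}\theta(\rho(x)\alpha)\,dx.
\]
This is the value of $\alpha$ at the origin in the corresponding Schr\"odinger model. Thus $\sum_\Lambda\delta_\Lambda(\alpha)$ is the Siegel Eisenstein series of $\alpha$ on $\bG'_l$, evaluated at the identity. We use the following case of \cite[Th\'eor\`eme 5]{Weil}; see also \cite{Yamana}.

\begin{theorem}[Weil]\label{SW}
Let $l=2m$ and $r>l+1$. Realize the Heisenberg representation of $V^l$ on $\sS(V(\A)^m)$ by means of two complementary Lagrangians. Then
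\[
\int_{[\bG]}\sum_{x\in V^m}\alpha(g^{-1}x)\,dg=\sum_\Lambda\delta_\Lambda(\alpha),
\]
and the series converges absolutely.
\end{theorem}

We need this on a single connected component, and we also need odd $l$.

\begin{lemma}\label{component}
Let $l\leqslant k$ and $\alpha_1,\dots,\alpha_l\in\sS$. Then $\int_{\Gamma\backslash G}\theta_{\alpha_1}\cdots\theta_{\alpha_l}$ equals $\sum_\Lambda\delta_\Lambda(\alpha_1\otimes\dots\otimes\alpha_l)$ if $l$ is even, and $0$ if $l$ is odd.
\end{lemma}

\begin{proof}
By strong approximation for the spin group, $\bG(\Q)GK_f$ is a subgroup of $\bG(\A)$ containing the commutators, and it has finite index. So for a function $F$ on $[\bG]/K_f$ we have $\int_{\Gamma\backslash G}F=\sum_\chi\int_{[\bG]}\chi F$, where $\chi$ runs over the characters of the quotient.

Let $l=2m$, and let $F$ be the integrand in Theorem \ref{SW} for $\alpha=\bigotimes\alpha_a$. As $G$ has no non-trivial characters, $F$ agrees with $\prod\theta_{\alpha_a}$ on $G$. We must show that $\int\chi F=0$ for $\chi\neq1$. Since $V$ is anisotropic, the stabilizer of $x\in V^m$ is $\mathrm U(V')$ for a non-degenerate subspace $V'$ of rank $r'\geqslant r-m\geqslant3$. After unfolding, it suffices to show that if $\chi$ is trivial on $\mathrm U(V')(\A)$ then $\chi=1$.

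At a prime $p$ where $B$ splits, $\mathrm U(V')(\Q_p)$ contains a conjugate of every reflection, so $\chi_p=1$. The identity component $\bG^\circ$ is a rational variety, by the Cayley transform, and so has weak approximation. Hence $\chi$ is trivial on $\bG^\circ(\Q_v)$ at the finitely many other places. Finally, $\bG^\circ(\Q_p)=\bG(\Q_p)$ when $B$ ramifies at $p$, and $\mathrm U(V')(\R)$ contains a reflection. Thus $\chi=1$.

For $l=2m+1$ we treat the first $2m$ factors in the same way. Unfolding then leads to the values at $h=1$ of functions
\[
I(h)=\int_{[\mathrm U(V')]}\chi'(g)\,\theta(\omega(g,h)\alpha')\,dg,\qquad h\in[\bG'],
\]
where $\chi'$ is a unitary character and $\alpha'$ lies in the Weil representation of $V'$. Suppose that $I\neq0$, and let $p$ be a prime at which all the data are unramified. By the unramified correspondence \cite{Rallis}, $I$ is a Hecke eigenfunction whose Satake parameter has absolute value $p^{\pm(r'-1)}$, normalized so that constants have parameter $p^{\pm1}$. As $r'\geqslant3$, this is impossible for a bounded function. But $[\bG']$ is compact, so $I=0$.
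\end{proof}

\subsection{Bounds for the terms}

\begin{lemma}\label{converge}
Let $2m\leqslant k$. There is a summable function $\Xi$ on $\bG'_m(\Q)$ such that
\[
|\langle\beta_1\otimes\dots\otimes\beta_m,\omega^+(\gamma)(\beta_1'\otimes\dots\otimes\beta_m')\rangle|\ll\Xi(\gamma),
\]
uniformly for $\beta_a,\beta_a'$ in a bounded subset of $\sS^+$.
\end{lemma}

\begin{proof}
By the Cartan decomposition, an element $\gamma\in\bG_m'(\Q_v)$ lies in a maximal split torus, up to factors from a compact set on each side. Let $a_1\geqslant\dots\geqslant a_m\geqslant1$ be the $m$ largest absolute values of the eigenvalues of this torus element in the standard representation of $\mathrm{Sp}_{2m}$. Put $\|\gamma\|_v=a_1\cdots a_m$.

The torus acts by dilations in a suitable Schr\"odinger model. The local matrix coefficients are therefore $O(\|\gamma\|_\infty^{-n/2})$ at infinity and $O(\|\gamma\|_p^{-r})$ at $p$, with constant $1$ for almost all $p$. So we take $\Xi(\gamma)=\|\gamma\|_\infty^{-n/2}\prod_p\|\gamma\|_p^{-r}$.

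In Cartan coordinates, Haar measure has density $O(\prod_j a_j^{2(m+1-j)})$, uniformly in $v$. Hence $\int\|\gamma\|_v^{-s}d\gamma$ is finite for $s>2m$, and equals $1+O(p^{2m-s})$ for almost all $p$. Since $n/2>2m$ and $r>2m+1$, the function $\Xi$ is integrable on $\bG'_m(\A)$. It changes by a bounded factor under translation by a compact set, so it is summable over the discrete subgroup $\bG'_m(\Q)$.
\end{proof}

For $l\leqslant k$ and $F_a\in L^k(\Gamma\backslash G)$, we measure the failure of Wick's formula by
\[
\cW(F_1,\dots,F_l)=\int F_1\cdots F_l-\sum_{\mathcal P}\prod_{\{a,b\}\in\mathcal P}\int F_aF_b.
\]
By H\"older's inequality this is a bounded multilinear form on $L^k$.

\begin{prop}\label{wick}
Let $\psi,\psi_a\in\sS(\R)$, and let $\beta,\beta_a$ lie in a bounded subset of $\sS^+$. Then
\begin{equation}\label{Lk}
\|\theta_{\psi\otimes\beta}\|_k\ll\|\psi\|_2.
\end{equation}
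Moreover, for $l\leqslant k$ and every $\epsilon>0$,
\begin{equation}\label{defect}
|\cW(\theta_{\psi_1\otimes\beta_1},\dots,\theta_{\psi_l\otimes\beta_l})|\leqslant\epsilon\prod_a\|\psi_a\|_2+O_\epsilon\Big(\sum_a\|\psi_a\|_U\prod_{b\neq a}\|\psi_b\|_2\Big).
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{component} we may assume that $l=2m$. Put $\alpha_a=\psi_a\otimes\beta_a$, normalize $\|\psi_a\|_2=1$, and let $\Lambda$ be a Lagrangian. Because $B$ is a division algebra, $\Lambda$ projects isomorphically onto $B^I$ for some set $I$ of $m$ indices. It is thus a graph, which we write as $\{(x,x\gamma\iota):x\in B^I\}$. Isotropy says exactly that $\gamma\in\bG'_m(\Q)$. Write $\alpha_I=\bigotimes_{a\in I}\alpha_a$, and similarly for $\psi$ and $\beta$. By \eqref{C} and \eqref{parseval},
\begin{align*}
\delta_\Lambda(\alpha_I\otimes\alpha_{I^c})&=\int_{[V^m]}\theta(\rho(x)\alpha_I)\,\overline{\theta(\rho(x)\omega(\gamma)C\alpha_{I^c})}\,dx\\
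&=\langle\psi_I,\sigma(\gamma)C^-\psi_{I^c}\rangle\,\langle\beta_I,\omega^+(\gamma)C^+\beta_{I^c}\rangle.
\end{align*}
The first factor has modulus at most $1$, and the second is $O(\Xi(\gamma))$. As $(I,\gamma)$ determines $\Lambda$, the series $\sum_\Lambda\delta_\Lambda$ has a summable majorant independent of the $\psi_a$. Taking $l=k$ and using $\overline{\theta_\alpha}=\theta_{C\alpha}$, we obtain \eqref{Lk}.

The matrix $\gamma$ is monomial exactly when $\Lambda=\bigoplus_{\{a,b\}\in\mathcal P}\Lambda_{ab}$ for a pairing $\mathcal P$ and Lagrangians $\Lambda_{ab}\subset B^{\{a,b\}}$. The pairing is then unique, and $\delta_\Lambda$ is the tensor product of the $\delta_{\Lambda_{ab}}$. By the case $l=2$ of Lemma \ref{component}, these $\Lambda$ contribute exactly Wick's sum. Among the other $\Lambda$, those outside a finite set contribute at most $\epsilon$ in total. To the finitely many that remain we apply Lemma \ref{purity}.
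\end{proof}

By \eqref{Lk}, the map $\psi\mapsto\theta_{\psi\otimes\beta}$ and the proposition extend to all $\psi\in L^2(\R)$. For fixed $\beta_f$, the best constant in \eqref{Lk} is a seminorm of $\beta_\infty$ which is bounded on bounded sets, hence continuous.

\section{Lifts from a Shimura curve}\label{sec:lifts}

\subsection{Data at the finite places}

Let $\Sigma$ be a large finite set of primes containing $2$, outside which all our data are unramified. For $p\notin\Sigma$, let $\alpha_p$ be the unramified unit vector in the local Weil representation, and let $K_p\subset\bG(\Q_p)$ and $K_p'\subset\bG'(\Q_p)$ be the maximal compact subgroups fixing it.

Let $p\in\Sigma$. As $r\geqslant4$, the space $V(\Q_p)$ contains a hyperbolic plane over $B_p$ \cite[Ch.~10]{Scharlau}. The local Weil representation therefore has a mixed model $\sS(B_p)\otimes\sS_p'$, in which $\bG'(\Q_p)$ acts on the first factor by right translation. Choose a unit vector $\alpha'_p\in\sS'_p$, and a compact open subgroup $U_p\subset B_p^\times$ so small that $K'_p=U_p\cap\bG'(\Q_p)$ is torsion-free and fixes $\alpha_p'$. For $i\geqslant1$ let $\alpha_p^{(i)}$ be a unit vector proportional to $1_{p^iU_p}\otimes\alpha'_p$. Comparing supports gives $\langle\omega(h)\alpha_p^{(i)},\alpha_p^{(i')}\rangle=\delta_{ii'}1_{K'_p}(h)$.

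Let $\alpha_f^{(i)}\in\sS_f$ be the product of these local vectors, and give $K'=\prod K_p'$ volume $1$. Then
\[
\langle\omega(h)\alpha_f^{(i)},\alpha_f^{(i')}\rangle=\delta_{ii'}\phi(h)\qquad(h\in\bG'(\A_f))
\]
for a function $\phi$ equal to $1$ on $K'$. The proof of Lemma \ref{converge} gives $\int|\phi|=\prod_{p\notin\Sigma}(1+O(p^{2-r}))$. We take $\Sigma$ so large that $\int|\phi|\leqslant3/2$.

By strong approximation, $X=[\bG']/K'$ equals $\Gamma'\backslash\SL_2(\R)$ for a torsion-free cocompact lattice $\Gamma'$. The Hecke operator $R(\phi)$ on $L^2(X)$ satisfies
\begin{equation}\label{nearid}
\|R(\phi)-1\|\leqslant1/2.
\end{equation}
Let $\cG\in\sS(\R^n)$ be the unit Gaussian and put $\beta^{(i)}=\cG\otimes\alpha_f^{(i)}$. We shall use $1\leqslant i\leqslant M$ for a fixed $M$. At the primes in $\Sigma$, we choose $K_p$ so small that $K_f=\prod K_p$ fixes these vectors and $\Gamma$ is torsion-free.

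\subsection{A vector-valued modular form}

Let $\mathcal H=L^2(X;L^2(\R))$. The group $\mathrm{Mp}_2(\R)$ acts on it by $(\Pi(h')\bx)(h)=\sigma(h')\bx(hh')$. This action preserves both the Hilbert norm and
\[
\|\bx\|_U=\Big(\int_X\|\bx(h)\|_U^2\,dh\Big)^{1/2}\leqslant\|\bx\|.
\]
For $\bx\in\mathcal H$ and $\beta=\beta_\infty\otimes\alpha_f^{(i)}$ we define
\[
\Theta(\bx,\beta)=\int_X\theta_{\omega(h)(\bx(h)\otimes\beta)}\,dh.
\]
We may integrate over a bounded fundamental domain, on which the vectors $\omega^+(h)\beta$ form a bounded set. So \eqref{Lk} gives
\begin{equation}\label{ThetaLk}
\|\Theta(\bx,\beta)\|_k\ll_\beta\|\bx\|,
\end{equation}
where the constant is a continuous seminorm of $\beta_\infty$.

Let $A,A^*$ be the annihilation and creation operators on $L^2(\R)$, with $[A,A^*]=1$. Define a basis $H,E_\pm$ of $\mathfrak{sl}_2(\C)$ by
\[
\sigma(H)=\tfrac12A^*A+\tfrac14,\qquad\sigma(E_+)=\tfrac12A^{*2},\qquad\sigma(E_-)=\tfrac12A^2.
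\]
Then $[H,E_\pm]=\pm E_\pm$ and $[E_-,E_+]=2H$. Under $\omega^+$ we have $H\cG=-\frac n4\cG$ and $E_+\cG=0$. Let $e_j$ be the unit Hermite function of degree $2j$, so that
\[
A^*Ae_j=2je_j,\qquad E_+e_j=s_je_{j+1},\qquad E_-e_{j+1}=s_je_j,\qquad s_j=\sqrt{(j+1)(j+\tfrac12)}.
\]

Put $\kappa=(n-1)/4$. For $t$ larger than a suitable constant, let $\mathcal U_t\subset L^2(X)$ be the space of $u$ with $Hu=\kappa u$ and Casimir eigenvalue $\frac14+t^2$. These are the Maass forms of integral weight $(n-1)/2$ on the Shimura curve. For $u\in\mathcal U_t$ define $u_0=u$ and
\[
E_-u_j=-t_ju_{j+1},\qquad t_j=\sqrt{(j+\tfrac12-\kappa)^2+t^2}.
\]
Then $\|u_j\|=\|u\|$ and $E_+u_{j+1}=-t_ju_j$. Note that
\begin{equation}\label{st}
s_j^2-t_j^2=\tfrac n2j-t^2+c(n)
\end{equation}
for a constant $c(n)$. Define $c_j>0$ by $c_{j+1}=c_jt_j/s_j$ and $\sum_{j\geqslant0}c_j^2=1$.

\begin{lemma}\label{weights}
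This normalization is possible, and $c_j^2\ll t^{-2}(1+j/t^2)^{-4}$.
\end{lemma}

\begin{proof}
By \eqref{st}, $c_{j+1}^2/c_j^2=1-(\frac n2j-t^2+c(n))/s_j^2$. For $j\geqslant t^2$ this is at most $1-4/j$, because $n\geqslant11$ and $t$ is large. So $j^4c_j^2$ decreases in this range, and $\sum c_j^2$ converges. The sequence is largest at $j=2t^2/n+O(1)$. For $t^2/n\leqslant j\leqslant t^2$ the ratio is $1+O(t^{-2})$, so all these $c_j$ are comparable to the maximum. The normalization then forces $\max c_j^2\ll t^{-2}$.
\end{proof}

We now set
\[
\bv_u=\sum_{j\geqslant0}c_j\,u_j\otimes e_j\in\mathcal H,\qquad f_u^{(i)}=\Theta(\bv_u,\beta^{(i)}),
\]
and extend both maps linearly to $\bigoplus_t\mathcal U_t$. The map $u\mapsto\bv_u$ is an isometry. For $u\in\mathcal U_t$, Lemma \ref{weights} lets us apply $H$ and $E_\pm$ termwise, and we find
\begin{equation}\label{lowest}
\Pi(H)\bv_u=\tfrac n4\bv_u,\qquad\Pi(E_-)\bv_u=0.
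\end{equation}
Thus $\bv_u$ is a lowest weight vector whose weight does not depend on $t$. In particular it is smooth, and $\|\Pi(E_+)\bv_u\|^2=\frac n2\|u\|^2$. The coefficient of $u_j\otimes e_{j+1}$ in $\Pi(E_+)\bv_u$ is $c_js_j-c_{j+1}t_j=c_j(s_j^2-t_j^2)/s_j$. Using \eqref{st} and $Ae_0=0$, we obtain
\begin{equation}\label{ODE}
\tfrac12A^2\,\Pi(E_+)\bv_u=\big(\tfrac n4A^*A-t^2+c(n)\big)\bv_u.
\end{equation}

\subsection{Properties of the lifts}

\begin{prop}\label{lifts}
\leavevmode
\begin{enumerate}
\item\label{l1} If $u\in\mathcal U_t$, then $f_u^{(i)}$ is a Laplace eigenfunction on $Y$ of frequency $2t$. If $u$ is a Hecke eigenform away from $\Sigma$, then so is $f_u^{(i)}$, with eigenvalues independent of $i$.
\item\label{l2} For $u\in\bigoplus_t\mathcal U_t$, the $f_u^{(i)}$ are mutually orthogonal, and $\|f_u^{(i)}\|_k\ll\|u\|\asymp\|f_u^{(i)}\|_2$.
\item\label{l3} If $u\in\mathcal U_t$, then $\|f_u^{(i)}\|_\infty\ll t\|u\|$.
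\end{enumerate}
\end{prop}

\begin{proof}
\eqref{l1} Put $\Theta_j=\Theta(u_j\otimes e_j,\beta^{(i)})$. Since $\omega(E_+)(e_j\otimes\cG)=s_je_{j+1}\otimes\cG$, integration by parts on $X$ gives $s_j\Theta_{j+1}=t_j\Theta_j$. Hence $\Theta_j=c_j\Theta_0/c_0$ and $f_u^{(i)}=\Theta_0/c_0$. But $\Theta_0$ is the usual theta lift of $u$, formed with the Gaussian $e_0\otimes\cG$. It is $\mathrm{SO}(n)$-invariant, and the assertions are the standard correspondence of Casimir operators and of spherical Hecke algebras; see \cite{Howe,Rallis} or \cite[\S8]{BM}.

\eqref{l2} By Lemma \ref{component} and the proof of Proposition \ref{wick}, $\langle\theta_\alpha,\theta_{\alpha'}\rangle=\sum_{\gamma\in\bG'(\Q)}\langle\omega(\gamma)\alpha,\alpha'\rangle$. Unfolding gives Rallis's inner product formula in the form
\[
\langle f_u^{(i)},f_u^{(i')}\rangle=\delta_{ii'}\int_{\SL_2(\R)}\langle\Pi(h)\bv_{R(\phi)u},\bv_u\rangle\,\langle\omega^+(h)\cG,\cG\rangle\,dh.
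\]
A unitary lowest weight representation is determined by its weight. So by \eqref{lowest} the first factor equals $\langle R(\phi)u,u\rangle\overline{\langle\omega^+(h)\cG,\cG\rangle}$. The integral is therefore a fixed positive multiple of $\langle R(\phi)u,u\rangle$. Now apply \eqref{nearid} and \eqref{ThetaLk}.

\eqref{l3} For $\alpha\in\sS$, the function $|\theta(\rho(x)\alpha)|$ is continuous on the compact set $[V]$. Hence $\theta(\omega(g,h)(\rho(x)e_0\otimes\beta^{(i)}))$ is bounded, uniformly for $x\in\R^2$ and for $g,h$ in compact sets. Expanding $\psi=\int\langle\psi,\rho(x)e_0\rangle\rho(x)e_0\,dx$, we get
\[
\|\theta_{\omega(h)(\psi\otimes\beta^{(i)})}\|_\infty\ll\int_{\R^2}|\langle\psi,\rho(x)e_0\rangle|\,dx\ll t\,\|(1+t^{-2}A^*A)\psi\|_2.
\]
The last step is Cauchy--Schwarz with the weight $1+|x|^2/t^2$, using that $\rho(x)e_0$ is an eigenvector of $A$ with eigenvalue of size $|x|$. Take $\psi=\bv_u(h)$, integrate over $h$, and use Lemma \ref{weights}.
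\end{proof}

\section{Gowers uniformity}\label{sec:uniform}

In this section $u\in\mathcal U_t$ runs through a sequence of unit vectors with $t\to\infty$, and $\bv=\bv_u$. All limits are taken along this sequence.

We identify the phase plane with $\C$, with coordinate $\zeta=\xi+i\eta$. Let $\Op$ be the Weyl quantization on $L^2(\R)$, scaled so that $\Op(\zeta)=A/t$. It acts pointwise on $\mathcal H$. We use the following standard facts \cite[Chs.~4, 5, 14]{Zworski}. For $a\in C_c^\infty(\C)$ we have $\|\Op(a)\|\leqslant\sup|a|+o(1)$. If $b$ is a polynomial, or is bounded with all its derivatives, then $\Op(a)\Op(b)$ and $\Op(b)\Op(a)$ equal $\Op(ab)+o(1)$ in norm. For $\chi\in C_c^\infty(\R)$ we have $\Op(\chi(|\zeta|^2))=\chi(A^*A/t^2)+o(1)$, and $\Op(\chi\circ L)=\chi(\Op(L))$ for every real linear form $L$.

In particular, Lemma \ref{weights} shows that for each $\epsilon>0$ there is a radial $a_\epsilon\in C_c^\infty(\C^\times)$ with
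\begin{equation}\label{tight}
\limsup\|\bv-\Op(a_\epsilon)\bv\|\leqslant\epsilon.
\end{equation}
The aim of this section is the following.

\begin{prop}\label{uniform}
For every $a\in C_c^\infty(\C^\times)$ we have $\|\Op(a)\bv\|_U\to0$.
\end{prop}

It suffices to prove this along a subsequence of any given sequence.

\subsection{The action on symbols}

An element of $\mathfrak{sl}_2(\R)$ has the form $Z=ixH+zE_+-\bar zE_-$, with $x\in\R$ and $z\in\C$. Let $D_Z$ be the real linear vector field with $D_Z\zeta=\frac{ix}2\zeta+z\bar\zeta$, and write $e^{sZ}\zeta$ for its flow. This is the standard action of $\SL_2(\R)$ on the plane, and $[\Pi(Z),\Op(a)]=-\Op(D_Za)$. Define
\[
b_Z=\frac n2\,\frac{D_Z\zeta}{\zeta}-\frac{2z}{\zeta^2},\qquad W=|\zeta|^{-n/2}e^{-1/|\zeta|^2}.
\]
Since $D_Z|\zeta|^{-2}=-2\,\mathrm{Re}(z/\zeta^2)$, we have $\mathrm{Re}\,b_Z=-D_Z\log W$. For $a\in C_c^\infty(\C^\times)$ put
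\[
J(a)=\Op(a/W)\bv,\qquad a_Z(\zeta)=a(e^{-Z}\zeta)\exp\Big(i\int_0^1\mathrm{Im}\,b_Z(e^{-sZ}\zeta)\,ds\Big).
\]
The map $a\mapsto a_Z$ extends to a unitary operator on $L^2(\C)$.

\begin{lemma}\label{egorov}
We have $\Pi(\exp Z)J(a)=J(a_Z)+o(1)$ in $\mathcal H$, uniformly for bounded $Z$.
\end{lemma}

\begin{proof}
Apply $2t^{-2}\Op(a/\zeta^2)$ to \eqref{ODE}. As $\Pi(E_+)\bv$ is bounded, we get
\[
\Op(a)\Pi(E_+)\bv=\Op\Big(a\cdot\Big(\frac{n\bar\zeta}{2\zeta}-\frac2{\zeta^2}\Big)\Big)\bv+o(1).
\]
With \eqref{lowest}, this gives $\Op(a)\Pi(Z)\bv=\Op(ab_Z)\bv+o(1)$. Replacing $a$ by $a/W$ and using the commutator formula, we obtain
\[
\Pi(Z)J(a)=J(-D_Za+i(\mathrm{Im}\,b_Z)a)+o(1),
\]
uniformly for $a$ in a bounded subset of $C_c^\infty(\C^\times)$. Now $\partial_sa_{sZ}=-D_Za_{sZ}+i(\mathrm{Im}\,b_Z)a_{sZ}$. Hence the derivative of $\Pi(\exp(-sZ))J(a_{sZ})$ is $o(1)$ for $0\leqslant s\leqslant1$.
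\end{proof}

Define $F_a\in L^1(X)$ by $F_a(h)=\|J(a)(h)\|_2^2$.

\begin{lemma}\label{equi}
Along a subsequence, there is $c\geqslant0$ such that $F_a\to c\|a\|_2^2$ in $L^1(X)$ for all $a\in C_c^\infty(\C^\times)$.
\end{lemma}

\begin{proof}
As in the usual construction of semiclassical measures, along a subsequence there is a positive Radon measure $\mu$ on $X\times\C^\times$ such that
\[
\int_X\varphi(h)\langle\Op(b/W^2)\bv(h),\bv(h)\rangle\,dh\to\int\varphi\otimes b\;d\mu
\]
for $\varphi\in C(X)$ and $b\in C_c^\infty(\C^\times)$. In particular $\int\varphi F_a\to\int\varphi\otimes|a|^2d\mu$. Lemma \ref{egorov} gives
\begin{equation}\label{Fshift}
F_a(\,\cdot\,\exp Z)=F_{a_Z}+o(1)\quad\text{in }L^1(X).
\end{equation}
So $\mu$ is invariant under $(h,\zeta)\mapsto(hh'^{-1},h'\zeta)$ for all $h'\in\SL_2(\R)$. The group $\SL_2(\R)$ is transitive on $\C^\times$ with unipotent stabilizers. Such measures therefore correspond to finite measures on $X$ invariant under the horocycle flow. This flow is uniquely ergodic, by Furstenberg's theorem \cite{Furstenberg}. Hence $\mu=c\,dh\,d\zeta$, and $F_a\to c\|a\|_2^2$ weakly.

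By \eqref{Fshift}, $\|F_a(\,\cdot\,\exp Z)-F_a\|_1\ll_a|Z|+o(1)$ for $|Z|\leqslant1$. Thus $F_a$ is eventually as close as we like in $L^1$ to its convolution with a fixed bump function of small support. That convolution converges uniformly to $c\|a\|_2^2$.
\end{proof}

\subsection{A limiting seminorm}

By Lemma \ref{equi}, $\limsup\|J(a)\|_U\leqslant c^{1/2}\|a\|_2$. After a diagonal argument we may assume that
\[
\sN(a)=\lim\|J(a)\|_U
\]
exists for all $a\in C_c^\infty(\C^\times)$. It extends to a seminorm on $L^2(\C)$, and by Lemma \ref{egorov},
\begin{equation}\label{N1}
\sN(a)\ll\|a\|_2,\qquad\sN(a_Z)=\sN(a).
\end{equation}
We must show that $\sN=0$.

\begin{lemma}\label{strips}
If a bounded convex set $P$ is cut by equally spaced parallel lines into pieces $P_j$, then $\sN(1_P)^2\ll\sum_j\sN(1_{P_j})^2$, with an absolute constant.
\end{lemma}

\begin{proof}
Let the lines be $L=\vartheta+j$, where $L$ is a real linear form, $0\leqslant\vartheta<1$ and $j\in\Z$. Let $\chi_j$ be a smooth partition of unity on $\R$, with $\chi_j$ supported in a small neighborhood of $[\vartheta+j,\vartheta+j+1]$. For $a\in C_c^\infty(\C^\times)$, the vector $J(a)$ is the finite sum of the vectors
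\[
J(a\cdot\chi_j\circ L)=\chi_j(\Op(L))J(a)+o(1).
\]
An element of $\sigma(\mathrm{Mp}_2(\R))$ conjugates $\Op(L)$ to multiplication by the variable. So Lemma \ref{decouple}, applied at each $h\in X$, gives $\sN(a)^2\ll\sum_j\sN(a\cdot\chi_j\circ L)^2$. By \eqref{N1} we may let $a$ tend to $1_P$, and the $\chi_j$ to indicator functions.
\end{proof}

The next lemma improves on the trivial bound $\sN(1_P)^2\ll\ell^{16}$ for thin sets pointing at the origin.

\begin{lemma}\label{thin}
Let $\ell$ be small. Let $P$ be a convex set of diameter $O(\ell)$, contained in a fixed compact subset of $\C^\times$, and lying within $O(\ell^{15})$ of a ray from the origin. Then $\sN(1_P)^2\ll\ell^{16+1/4}$.
\end{lemma}

\begin{proof}
For $Z=ixH$, the function $a_Z$ is a rotation of $a$ times a constant phase. We may thus assume that the ray is the positive $\xi$-axis. Put $S=\ell^{-7}$ and $\delta=\ell^2$.

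Take $Z$ with $x=-1$ and $z=i/2$. Its flow is $(\xi,\eta)\mapsto(\xi+s\eta,\eta)$, and $\mathrm{Im}\,b_Z=-\xi^{-2}+O(|\eta|)$ near $P$. For $0\leqslant s\leqslant S$ we therefore have
\[
(1_P)_{sZ}=1_{e^{sZ}P}\exp\big(-is/\xi^2+O(S^2\ell^{15})\big),\qquad S^2\ell^{15}=\ell.
\]
Each horizontal section of $P$ is an interval, which the flow moves by $O(S\ell^{15})$. So the symmetric difference of $P$ and $e^{sZ}P$ has area $O(\ell^{23})$. Hence $\|(1_P)_{sZ}-e^{-is/\xi^2}1_P\|_2^2\ll\ell^{18}$, and \eqref{N1} gives
\begin{equation}\label{avg}
\sN(1_P)^2\ll\frac1S\int_0^S\sN(e^{-is/\xi^2}1_P)^2\,ds+\ell^{18}.
\end{equation}

Let $a$ be a smooth approximation to $1_P$ with $|a|\leqslant1$, supported in a horizontal rectangle of sides $O(\ell)$ and $O(\ell^{15})$. Let $\chi\in C_c^\infty(0,\infty)$ be fixed, with $\chi(\xi)=1$ on this rectangle. After a unitary dilation, $\Op(\xi)$ is multiplication by the variable $\xi$, and
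\[
J(e^{-is/\xi^2}a)=e^{-is/\xi^2}\chi(\xi)J(a)+o(1).
\]
Apply Lemma \ref{oscillate} to $\chi J(a)(h)$, take fourth roots, and integrate over $h$. By H\"older's inequality,
\[
\frac1S\int_0^S\|J(e^{-is/\xi^2}a)\|_U^2\,ds\ll(S\delta^3)^{-1/4}\|F_a\|_1+\|F_a\|_1^{3/4}\big\|\max_jF_{a\chi_j}\big\|_1^{1/4}+o(1).
\]
Here the $\chi_j(\xi)$ are finitely many smooth cutoffs, equal to $1$ on $[j\delta,(j+1)\delta]$ and supported on intervals of length $3\delta$. By Lemma \ref{equi}, $\|F_a\|_1$ has limit $O(\ell^{16})$, and $\|\max_jF_{a\chi_j}\|_1$ has limit $c\max_j\|a\chi_j\|_2^2\ll\delta\ell^{15}$. Therefore
\[
\frac1S\int_0^S\sN(e^{-is/\xi^2}a)^2\,ds\ll\ell^{16}\big((S\delta^3)^{-1/4}+(\delta/\ell)^{1/4}\big)\ll\ell^{16+1/4}.
\]
Letting $a\to1_P$ in $L^2$ and using \eqref{avg} proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{uniform}}

By \eqref{N1}, rotation and density, it suffices to show that $\sN(1_Q)=0$ for each compact rectangle $Q\subset\{\xi>0\}$.

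Cut $Q$ into $O(\ell^{-1})$ vertical strips of width $\ell$, and consider one of them, on which $\xi=\xi_0+O(\ell)$. We claim that $i$ further rounds of cutting as in Lemma \ref{strips} divide it into $O(\ell^{-i})$ convex pieces, on each of which $\eta-\tau\xi=O(\ell^i)$ for some slope $\tau=O(1)$ depending on the piece.

For $i=0$ take $\tau=0$. Given a piece at stage $i$, cut it along level lines of $\eta-\tau\xi$ at spacing $\ell^{i+1}$. This gives $O(\ell^{-1})$ new pieces. On each of them $\eta-\tau\xi=w+O(\ell^{i+1})$ for a constant $w=O(\ell^i)$. With $\tau'=\tau+w/\xi_0$ we get
\[
\eta-\tau'\xi=w(1-\xi/\xi_0)+O(\ell^{i+1})=O(\ell^{i+1}),
\]
which proves the claim.

Taking $i=15$, we have cut $Q$ in sixteen rounds into $O(\ell^{-16})$ pieces satisfying the hypotheses of Lemma \ref{thin}. Lemma \ref{strips} now gives $\sN(1_Q)^2\ll_Q\ell^{1/4}$, and we let $\ell\to0$.\qed

\section{Proofs of Theorems \ref{main} and \ref{nodal}}\label{sec:proofs}

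\subsection{Wick's formula for the lifts}

For an eigenfunction $f$ of frequency $\lambda$ and $y\in\R^n$, write $f[y](g)=f(g\exp(y/\lambda))$. If $f'$ has the same frequency, then averaging over $\mathrm{SO}(n)$ gives
\begin{equation}\label{twopoint}
\int_{\Gamma\backslash G}f[y]\,f'[y']=\cJ_\lambda(y,y')\int_Yff'.
\end{equation}
Here $\cJ_\lambda(y,y')$ is the spherical function of frequency $\lambda$, evaluated at $\exp(-y'/\lambda)\exp(y/\lambda)$. It tends to $\cJ(y-y')$ locally uniformly as $\lambda\to\infty$.

\begin{prop}\label{wicklifts}
Let $u\in\mathcal U_t$ run through a bounded sequence with $t\to\infty$, and let $l\leqslant k$. Let each of $F_1,\dots,F_l$ be of the form $f_u^{(i)}[y]$ or its complex conjugate, where $i$ and $y$ depend on the index but not on $u$. Then $\cW(F_1,\dots,F_l)\to0$.
\end{prop}

\begin{proof}
We may assume that $\|u\|=1$. Call a sequence of functions \emph{basic} if it is a fixed linear combination of terms $\Theta(\Op(a)\bv_u,\beta)$ and their conjugates, with fixed $a\in C_c^\infty(\C^\times)$ and $\beta$. Integrating \eqref{defect} over $X^l$, and using Proposition \ref{uniform} and the invariance of $\|\cdot\|_U$, we see that $\cW$ tends to zero on basic sequences. The $F_a$ are bounded in $L^k$. So it suffices to approximate $f_u^{(i)}[y]$ in $L^k$ by basic sequences, with arbitrarily small error for large $t$.

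By \eqref{tight} and \eqref{ThetaLk}, we may replace $f_u^{(i)}$ by $F=\Theta(\Op(a_\epsilon)\bv_u,\beta^{(i)})$. Put $\lambda=2t$. The element $y\in\mathfrak p$ acts on $\sS(\R\times\R^n)$ as $A\otimes L_1+A^*\otimes L_2$, where $L_1,L_2$ are linear in the creation and annihilation operators on $\R^n$. Hence, up to $o(1)$ in $L^k$, the derivative $(y/\lambda)^jF$ is a sum of $2^j$ terms
\[
2^{-j}\,\Theta\big(\Op(\zeta^{j'}\bar\zeta^{j-j'}a_\epsilon)\bv_u,\;L\cG\otimes\alpha_f^{(i)}\big),
\]
where $L$ is a word of length $j$ in $L_1,L_2$. This sum is basic.

The function $L\cG$ is a combination of Hermite functions of degree at most $j$, and any fixed Schwartz seminorm of it is $O(C_1^j\sqrt{j!})$. So \eqref{ThetaLk} gives $\limsup\|(y/\lambda)^jF\|_k\ll C_2^j\sqrt{j!}$, where $C_1,C_2$ do not depend on $j$. By Taylor's formula, $F(g\exp(y/\lambda))$ is approximated in $L^k$ by its first $j$ Taylor terms, with limiting error $O(C_2^j/\sqrt{j!})$. This tends to zero as $j\to\infty$.
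\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take $M=1$, and let $\mathcal L$ be the space of all $f_u^{(1)}$ with $u\in\bigoplus_t\mathcal U_t$. By Proposition \ref{lifts} and Weyl's law on the Shimura curve, the part of $\mathcal L$ of frequency at most $T$ has dimension $\asymp T^2$ for large $T$.

It remains to pass to real forms. The Hecke operators away from $\Sigma$ are real and self-adjoint, since each $K_p$-double coset is its own inverse. Their joint eigenspaces with the Laplacian are therefore mutually orthogonal and stable under conjugation. By Proposition \ref{lifts}\eqref{l1}, $\mathcal L$ is the sum of its intersections $\mathcal E$ with these eigenspaces.

On $\mathcal E$, the real quadratic form $q(f)=\|\mathrm{Re}f\|_2^2$ satisfies $q(f)+q(if)=\|f\|_2^2$. So there is a real subspace $\mathcal E_0\subset\mathcal E$, of dimension $\dim_\C\mathcal E$, on which $q(f)\geqslant\frac12\|f\|_2^2$. Let $(f_j)$ be the union of orthonormal bases of the spaces $\mathrm{Re}\,\mathcal E_0$, ordered by frequency. Then $\lambda_j\asymp j^{1/2}$.

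Every finite real combination $\sum a_jf_j$ equals $\mathrm{Re}f_u^{(1)}$ for some $u$ with $\|u\|^2\ll\sum a_j^2$, and for a single $f_j$ we have $u\in\mathcal U_{\lambda_j/2}$. Parts \eqref{m1} and \eqref{m3} now follow from Proposition \ref{lifts}. Part \eqref{m2} follows from Proposition \ref{wicklifts}, the multilinearity of $\cW$, and \eqref{twopoint}.\qed

\subsection{Proof of Theorem \ref{nodal}}

Take $k=4$. The Bessel function $\cJ$ changes sign, so we may fix $R>0$ and $0<\epsilon\leqslant1/3$ with $\cJ(y)=-3\epsilon$ for $|y|=R$. Let $u\in\mathcal U_t$ be a Hecke eigenform with $\lambda=2t$ large. Let $F_1,\dots,F_M$ be the orthonormal functions obtained by normalizing the $f_u^{(i)}$, and put
\[
K_g(y)=\frac1M\sum_{i=1}^MF_i[y](g)\,\overline{F_i(g)}.
\]
By \eqref{twopoint}, the mean of $K_g(y)$ over $g$ is $\cJ_\lambda(y,0)$. By Proposition \ref{wicklifts} and Bessel's inequality, its variance is
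\[
\frac1M+\frac{\cJ(y)^2}{M^2}\sum_{i,i'}\Big|\int_YF_iF_{i'}\Big|^2+o(1)\leqslant\frac2M+o(1).
\]
The $L^4$ bound allows us to integrate this over $|y|\leqslant2R$, by dominated convergence. The function $K_g(y)-\cJ_\lambda(y,0)$ solves the rescaled eigenvalue equation in $y$, so interior elliptic estimates give
\[
\int_{\Gamma\backslash G}\sup_{|y|\leqslant R}|K_g(y)-\cJ(y)|^2\,dg\ll_n\frac1M+o(1).
\]
They also give $\int\sup_{|y|\leqslant R}|F_i[y](g)|^2dg\ll_n1$.

Now fix $M$ large in terms of $n$; this fixes $\Gamma$. For large $\lambda$ there is a set of $g$ of measure at least $1/2$ on which
\[
|K_g(y)-\cJ(y)|\leqslant\epsilon\quad\text{and}\quad|F_i[y](g)|\leqslant C_3\qquad(|y|\leqslant R,\ 1\leqslant i\leqslant M),
\]
with $C_3$ independent of $\lambda$. By the pigeonhole principle, there are $z_1,\dots,z_M\in\C$ and a subset $\Omega$ of measure $\gg1$ on which $|F_i(g)-z_i|\leqslant\epsilon/C_3$ for all $i$. The real Hecke--Maass form $f=\mathrm{Re}\big(M^{-1}\sum\bar z_iF_i\big)$ then satisfies
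\[
|f[y](g)-\cJ(y)|\leqslant2\epsilon\qquad(g\in\Omega,\ |y|\leqslant R).
\]
So for each point in the image of $\Omega$ in $Y$, the form $f$ is positive at that point and negative on the sphere of radius $R/\lambda$ around it. The corresponding ball contains a nodal domain. The image of $\Omega$ has volume $\gg1$, so we can choose $\gg\lambda^n$ such balls which are disjoint. Hence $\mathcal N(f)\gg\lambda^n$.\qed

\end{document}
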